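\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\dbar}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathbf m}

\begin{document}
\title{\bf Pointwise and uniform estimates for $\bar\partial$ on homogeneous and convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the canonical solution of $\dbar u=f$ pointwise by an integral of the Bergman length of $f$ against the modulus of the Bergman kernel. The bound holds, with a constant depending only on the dimension, on every bounded domain that is biholomorphic to a convex domain and has a zero-free kernel. This includes all bounded homogeneous domains. It strengthens the sharp estimate of Dong, Li and Treuer, which we also extend to strictly pseudoconvex domains and convex domains of finite type. We show that their estimate fails on some bounded convex domain. Finally, we prove that uniform estimates fail on every Cartan domain of rank at least two, which answers a question of Henkin and Leiterer and proves a conjecture of Sergeev. They also fail on a smoothly bounded convex domain in $\C^4$.
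\end{abstract}

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, and let $A^p(\Omega)$ be the space of holomorphic functions in $L^p(\Omega)$. If the equation $\dbar u=f$ is solvable in $L^2(\Omega)$, then exactly one solution, the canonical one, is orthogonal to $A^2(\Omega)$.

Bounded $\dbar$-closed $(0,1)$-forms have bounded solutions on strictly pseudoconvex domains, by the work of Henkin, Grauert--Lieb and Kerzman (see \cite{Ke,Ra}). The same holds on convex domains of finite type \cite{Cu,DFF} and on polydiscs \cite{DPZ,Yu}. Sibony \cite{Si} showed that pseudoconvexity is not enough, and Du \cite{Du} recently gave counterexamples of finite type. Henkin and Leiterer \cite[p.~200]{HL} asked what happens on the Cartan classical domains of rank at least two. Sergeev conjectured that uniform estimates fail on the domains IV$(n)$, $n\ge3$ (see \cite[Section 1]{DLT}).

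A related problem arises when $f$ is measured in the Bergman metric $g$. Write $K$ for the Bergman kernel, $\beta$ for the Bergman distance, $\delta$ for the Euclidean distance to $\partial\Omega$, and $\|f\|_{g,\infty}$ for the essential supremum of $|f|_g$. On the ball, Berndtsson \cite{Be} proved that the canonical solution is $O(\log(2/\delta))$ when $\|f\|_{g,\infty}<\infty$. Dong, Li and Treuer generalized this as follows.

\begin{theorem}[\cite{DLT}]\label{old}
On a smoothly bounded strictly convex domain, a Cartan classical domain or a polydisc, the canonical solution satisfies
\begin{equation}\label{DLT}
|u(z)|\le C\|f\|_{g,\infty}\int_\Omega|K(z,w)|\,dv_w,\qquad z\in\Omega .
\end{equation}
\end{theorem}

Our main theorem moves $|f|_g$ inside the integral and enlarges the class of domains.

\begin{theorem}\label{main}
Let $\Omega\subset\C^n$ be a bounded domain, and let $f$ be a locally bounded $\dbar$-closed $(0,1)$-form with $|f|_g\in L^2(\Omega)$. In each case below the canonical solution $u$ exists.
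\begin{enumerate}
\item[(a)] If $\Omega$ is biholomorphic to a convex domain and $K$ has no zeros, then
\begin{equation}\label{new}
|u(z)|\le C\int_\Omega|K(z,w)|\,\big(1+\beta(z,w)^{1-2n}\big)\,|f(w)|_g\,dv_w,\qquad z\in\Omega,
\end{equation}
and \eqref{DLT} holds. Both constants depend only on $n$.
\item[(b)] If $\Omega$ is smoothly bounded and strictly pseudoconvex, then \eqref{new} holds with $1+|K|$ in place of $|K|$, and \eqref{DLT} holds.
\item[(c)] If $\Omega$ is smoothly bounded, convex and of finite type, then \eqref{DLT} holds, and the integral in \eqref{DLT} is comparable to $\log(2+1/\delta(z))$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item[(i)] Every bounded homogeneous domain is biholomorphic to a Siegel domain, which is convex, and has a zero-free kernel \cite{VGP,Gi}. So (a) applies to all bounded homogeneous domains, in any realization. Parts (a) and (b) together contain Theorem \ref{old}.
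\item[(ii)] On strictly pseudoconvex domains, \cite{DLT} obtains logarithmic growth for some solution, and the square of the logarithm for the canonical one. Part (b) removes this loss. For integral representations of the canonical solution on these domains, see Lieb and Range \cite{LR}.
\item[(iii)] As in \cite{Be,DLT}, we use the kernel as a weight. The $L^2$ estimates of those papers are replaced by an $L^1$ estimate valid on every convex domain (Theorem \ref{L1}).
\end{enumerate}

All the domains in Theorem \ref{old} are convex, so one may expect \eqref{DLT} to hold, and to be sharp, on every bounded convex domain. The lower bound is true in this generality, but the upper bound is not.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item[(a)] Let $\Omega\subset\C^n$ be bounded and convex, and let $z\in\Omega$. There is a $\dbar$-closed $f$ with $\|f\|_{g,\infty}\le1$ whose canonical solution satisfies $|u(z)|\ge c_n\int_\Omega|K(z,w)|\,dv_w$.
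\item[(b)] There are a bounded convex domain $\Omega$ and a $\dbar$-closed $(0,1)$-form $f$, continuous on $\overline\Omega$, such that $\|f\|_{g,\infty}<\infty$ and the canonical solution satisfies
\[
\sup_{z\in\Omega}\ |u(z)|\Big(\int_\Omega|K(z,w)|\,dv_w\Big)^{-1}=\infty .
\]
\end{enumerate}
\end{theorem}

Thus the hypothesis on zeros in Theorem \ref{main}(a) cannot be dropped. Our example has nonsmooth boundary and large dimension. We do not know whether \eqref{DLT} holds on all smoothly bounded convex domains.

The example rests on a construction that also settles the problems of Henkin--Leiterer and Sergeev.

\begin{theorem}\label{unif}
\begin{enumerate}
\item[(a)] Let $\Omega$ be a Cartan domain, classical or exceptional, in its standard circular realization. Suppose that its rank is at least two, and let $\mathbf a\ge1$ be its characteristic multiplicity. There is a $\dbar$-closed $(0,1)$-form $f$, smooth in $\Omega$ and continuous on $\overline\Omega$, such that every solution of $\dbar u=f$ satisfies
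\[
\sup_{t\Omega}|u|\ge c\,(1-t)^{-\mathbf a/4}\Big(\log\frac1{1-t}\Big)^{-2},\qquad \tfrac34\le t<1 .
\]
\item[(b)] There are a smoothly bounded convex domain $\Omega\subset\C^4$ and a $\dbar$-closed $(0,1)$-form, smooth in $\Omega$ and continuous on $\overline\Omega$, that has no bounded solution.
\end{enumerate}
\end{theorem}

Section 2 collects facts on the Bergman kernel and metric, and Section 3 contains the $L^1$ estimate. Theorems \ref{main}, \ref{unif} and \ref{sharp} are proved in Sections 4, 5 and 6, respectively.

\section{Bergman kernel and metric}

We write $K_z=K(\cdot,z)$, $K(z)=K(z,z)$, and $P$ for the Bergman projection. Convex domains may be unbounded, but are assumed to contain no complex line. In this section and the next, constants for convex domains depend only on $n$.

Let $\Omega$ be convex and $w\in\Omega$. The set $I_w=\{X:w+\lambda X\in\Omega\text{ for }|\lambda|\le1\}$ is the open unit ball of a norm $\|\cdot\|_w$. We have $\|X\|_w=\max|\xi(X)|$, where $\xi$ runs over the compact set of complex linear functionals with $\Real\xi(\cdot-w)<1$ on $\Omega$. Choose $\xi_1,\dots,\xi_n$ in this set with $|\det(\xi_1,\dots,\xi_n)|$ maximal, and call them \emph{adapted} at $w$. By Cramer's rule,
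\begin{equation}\label{adapt}
\max_j|\xi_j(X)|\le\|X\|_w\le n\max_j|\xi_j(X)|.
\end{equation}
The two descriptions of the norm also give
\begin{equation}\label{slow}
(1-r)\|X\|_{w'}\le\|X\|_w\le(1+r)\|X\|_{w'}\quad\text{if }\|w'-w\|_w\le r<1 .
\end{equation}
In the coordinates $\xi_j(\cdot-w)$, the domain lies between a polydisc of radius $1/n$ and a product of half-planes. Both $K(w)$ and $K(w)|X|_g^2$ decrease as the domain grows. This gives the known estimates (see \cite{NP})
\begin{equation}\label{comp}
K(w)\approx v(I_w)^{-1},\qquad |X|_{g(w)}\approx\|X\|_w .
\end{equation}

\begin{lem}\label{local}
Let $\Omega$ be convex, or smoothly bounded and strictly pseudoconvex, and let $z\in\Omega$.
\begin{enumerate}
\item[(i)] $|\partial\log K(z)|_g\le C$.
\item[(ii)] If $\varphi$ is continuous and $\dbar\varphi$ is locally bounded, then
\[
|\varphi(z)|\le C\int_\Omega|K_z|\big(|\varphi|+\beta(z,\cdot)^{1-2n}|\dbar\varphi|_g\big)\,dv .
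\]
\item[(iii)] If $H$ is holomorphic, then $\int_\Omega|H|\,\beta(z,\cdot)^{1-2n}\,dv\le C\int_\Omega|H|\,dv$.
\end{enumerate}
\end{lem}

\begin{proof}
There is an affine map $A$ of the unit ball $\mathbb B$ into $\Omega$, with $A(0)=z$, such that $A^*g$ is comparable to the Euclidean metric and $K(A\zeta)\approx v(A\mathbb B)^{-1}$ on $\mathbb B$. In the convex case take $A^{-1}(w)=2n(\xi_j(w-z))_j$, with $\xi_j$ adapted at $z$. In the other case take the ellipsoid with normal axis $c\delta(z)$ and tangential axes $c\delta(z)^{1/2}$, and use Fefferman's expansion \cite{Fe}.

It follows that $\beta(z,A\zeta)\approx|\zeta|$, and that $\beta(z,\cdot)\ge c$ outside $A(\frac12\mathbb B)$. The sub-mean value inequality now gives (iii). On $A\mathbb B$ we have $|K_z(w)|\le(K(z)K(w))^{1/2}\le CK(z)$. Cauchy's estimates give (i), and show that $|K_z|\ge K(z)/2$ on $A(c\mathbb B)$. For (ii), apply the Bochner--Martinelli formula to $\varphi\circ A$ times a cutoff function supported in $c\mathbb B$.
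\end{proof}

By (i) and the Donnelly--Fefferman estimate \cite{DF}, the equation $\dbar u=f$ has an $L^2$ solution on these domains whenever $f$ is $\dbar$-closed and $|f|_g\in L^2$.

\section{An $L^1$ estimate}

Estimates of the following kind are known on strictly pseudoconvex domains and on convex domains of finite type; see \cite{BA,BCD}. In the convex case we assume nothing about the boundary.

\begin{theorem}\label{L1}
Let $\Omega$ be convex, or smoothly bounded and strictly pseudoconvex. If $u$ and $\dbar u$ are locally integrable and $|\dbar u|_g\in L^1(\Omega)$, then there is a holomorphic function $H$ with
\[
\int_\Omega|u-H|\,dv\le C\int_\Omega|\dbar u|_g\,dv .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: $\Omega$ is bounded and convex, and $u\in C^\infty(\overline\Omega)$.}
By \eqref{slow} and \cite[Theorem 1.4.10]{Ho}, there is a smooth partition of unity $\{\chi_i\}$ with bounded overlap, such that $\chi_i$ is supported in $w_i+\frac12I_{w_i}$ and $|d\chi_i|_g\le C$. Let $\xi_{i1},\dots,\xi_{in}$ be adapted at $w_i$, and put $l_{ij}(z)=2-\xi_{ij}(z-w_i)$. On $\Omega$ we have $|l_{ij}(z)|\ge\max\{1,|\xi_{ij}(z-w_i)|\}$.

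Regard the $\xi_{ij}$ as constant $(1,0)$-forms in $w$, and define
\[
Q=\sum_i\chi_i(w)\sum_j\frac{\xi_{ij}}{l_{ij}(z)}\prod_{k<j}\frac{l_{ik}(w)}{l_{ik}(z)},\qquad
S=\sum_i\chi_i(w)\sum_j\overline{\xi_{ij}(w-z)}\,\xi_{ij}.
\]
Write $\langle Q,X\rangle$ for the value of $Q$ on the vector $X$. Telescoping gives
\[
\phi:=1-\langle Q,w-z\rangle=\sum_i\chi_i(w)\prod_j\frac{l_{ij}(w)}{l_{ij}(z)} .
\]
Put $\rho=\|w-z\|_w$, and take all derivatives and norms at $w$. By \eqref{adapt}--\eqref{comp},
\[
|\phi|\le\frac C{1+\rho},\quad|\dbar Q|_g\le C,\quad|S|_g\le C\rho,\quad|\dbar S|_g\le C(1+\rho),\quad\langle S,w-z\rangle\approx\rho^2 .
\]

The formula of Berndtsson and Andersson \cite[Theorem 1]{BA} states that, for smooth $\varphi$ with compact support,
\begin{equation}\label{BA}
\varphi(z)=\int_\Omega\dbar\varphi\wedge T+\int_\Omega\varphi R .
\end{equation}
Here, with dimensional constants $c_k$,
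\[
T=\sum_{k=0}^{n-1}c_k\,\phi^{3n-k}\,\frac{S\wedge(\dbar S)^{n-1-k}\wedge(\dbar Q)^k}{\langle S,w-z\rangle^{n-k}},\qquad R=c_n\,\phi^{2n}(\dbar Q)^n .
\]
The form $R$ is holomorphic in $z$, and the bounds above give
\[
|T|_g\le C\rho^{1-2n}(1+\rho)^{-3},\qquad|R|_g\le C(1+\rho)^{-2n}.
\]

The supporting hyperplane at a boundary point nearest to $w$ shows that $1+\rho\ge\delta(z)/\delta(w)$. The Euclidean norm of a $p$-form at $w$ is at most $C\delta(w)^{-p}$ times its $g$-norm. So in the Euclidean norm $R$ is bounded and $T=O(\delta(w)^3)$ near $\partial\Omega$, locally uniformly in $z$. Multiplying $u$ by cutoff functions with gradient $O(1/\delta)$, we see that \eqref{BA} holds for $\varphi=u$, and that $H=\int uR$ is holomorphic. The volume form of $g$ is comparable to $dv_w/v(I_w)$. Hence
\[
|u(z)-H(z)|\le C\int_\Omega|\dbar u(w)|_g\,\frac{\rho^{1-2n}(1+\rho)^{-3}}{v(I_w)}\,dv_w .
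\]
For each $w$, the integral of the fraction over $z\in\C^n$ is $2n\int_0^\infty(1+t)^{-3}dt=n$. The estimate follows.

\emph{Step 2: $\Omega$ is convex.}
Exhaust $\Omega$ by convex domains $\Omega_j\Subset\Omega$. By \eqref{comp}, the Bergman length of a form on $\Omega_j$ is at most $C$ times its Bergman length on $\Omega$. Apply Step 1 to mollifications of $u$. This gives holomorphic functions $H_j$ on $\Omega_j$ with
\[
\int_{\Omega_j}|u-H_j|\,dv\le C\int_\Omega|\dbar u|_g\,dv+1/j .
\]
Montel's theorem and Fatou's lemma give $H$. The result extends to biholomorphic images of $\Omega$, on multiplying $u$ by the square of the Jacobian.

\emph{Step 3: $\Omega$ is strictly pseudoconvex.}
By Narasimhan's lemma, we can cover $\overline\Omega$ by finitely many open sets $U_j$ such that $\Omega\cap U_j$ is biholomorphic to a convex domain. The metric $g$ is comparable to the Kobayashi metric of $\Omega$ \cite{Fe,Gr}. By monotonicity of the Kobayashi metric and \eqref{comp}, it is at most $C$ times the Bergman metric of $\Omega\cap U_j$. Step 2 therefore gives holomorphic $H_j$ such that $u_j=u-H_j$ satisfies the required bound on $\Omega\cap U_j$.

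Let $\{\chi_j\}$ be a subordinate partition of unity on $\overline\Omega$. The form $\dbar(\sum\chi_ju_j-u)=\sum u_j\dbar\chi_j$ is $\dbar$-closed, and its Euclidean $L^1$ norm obeys the same bound. By the $L^1$ estimate in \cite{Ke,Ra}, it equals $\dbar u_0$, where $u_0$ also obeys this bound. Take $H=u+u_0-\sum\chi_ju_j$.
\end{proof}

\section{Pointwise estimates}

Call $h\in A^2(\Omega)$ a \emph{majorant at $z$} if $h$ has no zeros, $|K_z|\le|h|$, and $hA^2(\Omega)$ is dense in $A^1(\Omega)$.

\begin{pro}[Key estimate]\label{key}
Let $\Omega$ be as in Theorem \ref{L1}, and let $h$ be a majorant at $z$. If $u\in L^2(\Omega)$ is orthogonal to $A^2(\Omega)$ and $f=\dbar u$ is locally bounded, then
\[
|u(z)|\le C\int_\Omega|h|\big(1+\beta(z,\cdot)^{1-2n}\big)|f|_g\,dv\le C\|f\|_{g,\infty}\int_\Omega|h|\,dv .
\]
For convex $\Omega$ the constants depend only on $n$.
\end{pro}

\begin{proof}
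We may assume that $\int|h||f|_g\,dv<\infty$. Apply Theorem \ref{L1} to $hu\in L^1$. The resulting function $H$ lies in $A^1$, so it can be approximated by functions $hH_1$ with $H_1\in A^2$. Thus for each $\epsilon>0$ there is $\varphi=u-H_1$ with
\[
\int_\Omega|h\varphi|\,dv\le C\int_\Omega|h||f|_g\,dv+\epsilon .
\]
Since $u=\varphi-P\varphi$, we have $|u(z)|\le|\varphi(z)|+\int|h\varphi|\,dv$. Apply Lemma \ref{local}(ii) and let $\epsilon\to0$. The second inequality follows from Lemma \ref{local}(iii).
\end{proof}

On bounded convex domains $A^2$ is dense in $A^1$, by dilation. It is also dense on strictly pseudoconvex domains \cite{Ke,Ra}. So on these domains the density condition holds whenever $h$ and $1/h$ are bounded.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $F:\Omega'\to\Omega$ be biholomorphic, with $\Omega'$ convex and with Jacobian $J$. The unitary map $u\mapsto J\cdot(u\circ F)$ preserves canonical solutions, and it multiplies both sides of \eqref{new} by the modulus of $J$ at the point of evaluation. Lemma \ref{local}(iii) is also invariant, through $H\mapsto J^2\cdot(H\circ F)$, and it turns \eqref{new} into \eqref{DLT}. So we may assume that $\Omega$ is convex, possibly unbounded, with $0\in\Omega$. It remains to show that $K_z$ is a majorant, that is, that $K_zA^2$ is dense in $A^1$.

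First, products of two $A^2$ functions are dense in $A^1$. Indeed, let $H\in A^1$. As $t\uparrow1$, the dilates $H(t\,\cdot)$ tend to $H$ in $A^1$. They are bounded, by the sub-mean value inequality, so they lie in $A^2$. With $\xi_j$ adapted at $0$, the functions $\prod_j(1-\xi_j/R)^{-2}$, $R>2$, lie in $A^2$. They tend boundedly to $1$ as $R\to\infty$. This proves the claim.

Now take a ball $B\Subset\Omega$ centered at $z$, and put $M(w)=\sup_{a\in B}|K(w,a)|$. The sub-mean value inequality in $a$ shows that $M\in L^2(\Omega)$. Since $K$ has no zeros, $a\mapsto\log(M(w)/|K(w,a)|)$ is harmonic and nonnegative on $B$. By Harnack's inequality, it is at least half its value at $z$ on a smaller ball $B'$ that does not depend on $w$. In other words,
\[
|K_a|^2\le M\,|K_z|,\qquad a\in B' .
\]
Thus $K_aK_{a'}\in K_zA^2$ for $a,a'\in B'$. The functions $K_a$, $a\in B'$, span a dense subspace of $A^2$. So the closure of $K_zA^2$ in $A^1$ contains all products of two $A^2$ functions, and hence equals $A^1$.
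\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $-r$ be a strictly plurisubharmonic defining function, and let
\[
X(w)=r(z)+\sum_jr_{z_j}(z)(w_j-z_j)+\tfrac12\sum_{j,k}r_{z_jz_k}(z)(w_j-z_j)(w_k-z_k).
\]
For a small fixed $\epsilon$ and $|w-z|<2\epsilon$, we have $\Real X(w)\ge c(\delta(z)+\delta(w)+|w-z|^2)$. By Fefferman's description of the kernel \cite{Fe}, $1+|K_z|\approx|X|^{-n-1}$ there, and $1+|K_z|\approx1$ for $|w-z|>\epsilon$.

Let $\chi$ be a cutoff function equal to $1$ for $|w-z|\le\epsilon$ and supported in $|w-z|<2\epsilon$. The form $\dbar(\chi\log X)$ is bounded uniformly in $z$. By the uniform estimate \cite{Ke}, it equals $\dbar b$ with $|b|\le C$. For a suitable constant $C$, the function
\[
h=C\exp\big((n+1)(b-\chi\log X)\big)
\]
is a majorant with $|h|\approx1+|K_z|$. Now apply Proposition \ref{key}, and note that $\int|K_z|\,dv\ge|P1(z)|=1$.
\end{proof}

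\begin{proof}[Proof of Theorem \ref{main}(c)]
For $z$ in a compact set, $K_z$ is uniformly bounded and a constant is a majorant. So let $z$ be near $\partial\Omega$. Let $r+1$ be the Minkowski functional of $\Omega$ about an interior point. Put $\Omega_j=\{r<r(z)+2^j|r(z)|\}\supset\Omega$ for $0\le j\le N$, where $2^N|r(z)|$ is comparable to a small fixed constant.

Let $\|\cdot\|_j$ be the norm of $\Omega_j$ at $z$, and let $V_j$ be the volume of its unit ball. By convexity, this ball is
\[
\{X:|r(z+\lambda X)-r(z)|<2^j|r(z)|\text{ for }|\lambda|\le1\},
\]
so it is comparable to McNeal's polydisc at scale $2^j|r(z)|$. Let $j(w)$ be the least $j$ with $\|w-z\|_j\le1$, or $N$ if there is none. If $\Omega$ has type $m$, then McNeal's estimates (\cite{Mc}; see also \cite{NPT}) read
\[
2^{j-k}\|X\|_j\le\|X\|_k\le C2^{(j-k)/m}\|X\|_j\quad(j\le k),\qquad|K(w,z)|\le C/V_{j(w)} .
\]

With $\xi_l$ adapted to $\Omega_j$ at $z$, set $\phi_j(w)=\prod_l2/(2-\xi_l(w-z))$. These functions are bounded on $\Omega$, and
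\[
|\phi_j-1|\le C\|w-z\|_j,\qquad|\phi_j|\le C/\|w-z\|_j .
\]
Hence $\sum_{j<j(w)}|\phi_j(w)|+\sum_{j(w)\le j<N}|\phi_j(w)-1|\le C$. Since $1\le V_{j+1}/V_j\le4^n$, the function
\[
h=\frac C{V_N}\exp\sum_{j<N}\phi_j\log\frac{V_{j+1}}{V_j}
\]
satisfies $|h(w)|\approx1/V_{j(w)}$. It is a majorant if $C$ is large, and $\int|h|\,dv\le C(N+1)\le C\log(1/\delta(z))$.

It remains to prove that $\int|K_z|\,dv\ge c\log(1/\delta(z))$. We use Bell's operator \cite{Bel}. Let $p\in\partial\Omega$ be nearest to $z$, with outer unit normal $\nu$, and put $H(w)=\log\big(\delta(z)+(p-w)\cdot\bar\nu\big)$. By convexity, $\delta\,(|H|+|\nabla H|)\le C$. Choose $a_j\in C^\infty(\overline\Omega)$ with $a_j=0$ and $\sum\partial a_j/\partial w_j=1$ on $\partial\Omega$. Then $b=H-\sum\partial(a_jH)/\partial w_j$ is bounded uniformly in $z$, and integration by parts gives $Pb=H$. Thus $|\log2\delta(z)|=|Pb(z)|\le C\int|K_z|\,dv$.
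\end{proof}

\section{Failure of uniform estimates}

Let $n\ge3$, $\lambda=(n-2)/2$ and $s(z)=\sum z_j^2$. Define $t_1\ge t_2\ge0$ by $t_1^2+t_2^2=2|z|^2$ and $t_1t_2=|s|$. The domain IV$(n)$ is $D=\{t_1<1\}$.

Let $\mathcal H_m$ be the space of harmonic homogeneous polynomials of degree $m$, extended holomorphically to $\C^n$. We give it the norm of $L^2(S^{n-1})$ with respect to normalized measure $dx$. Its dimension is $d_m\approx m^{2\lambda}$. For a real orthonormal basis $\{e_j\}$, put $\Phi_m=d_m^{-1}\sum|e_j|^2$.

The addition formula gives $\Phi_m=|s|^mC_m^\lambda(|z|^2/|s|)/C_m^\lambda(1)$, where $C^\lambda_m$ is the Gegenbauer polynomial. By the generating function, the numerator is the coefficient of $y^m$ in $(1-t_1^2y)^{-\lambda}(1-t_2^2y)^{-\lambda}$. Therefore
\[
\Phi_m=\frac{m!}{(2\lambda)_m}\sum_{j=0}^m\frac{(\lambda)_{m-j}(\lambda)_j}{(m-j)!\,j!}\,t_1^{2m-2j}t_2^{2j},
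\]
and the coefficients add up to $1$. On $D_0=\overline D\cap\{|s|\le\frac12\}$ we have $t_2^2\le\frac12$, so the sum over $j$ is $O(m^{\lambda-1})$. Also $m!/(2\lambda)_m\approx m^{1-2\lambda}$. Consequently
\begin{equation}\label{Phi}
|s|^{2m}\le\Phi_m\le1\ \text{ on }\overline D,\qquad\Phi_m\le Cm^{-\lambda}\ \text{ on }D_0 .
\end{equation}

\begin{lem}\label{random}
For $m\ge2$ there is $Y_m\in\mathcal H_m$ of norm $1$ with
\[
\|Y_m\|_{C^j(\overline D)}\le Cm^j\sqrt{\log m}\quad(j=0,1,2),\qquad\sup_{D_0}|Y_m|\le Cm^{-\lambda/2}\sqrt{\log m}.
\]
\end{lem}

\begin{proof}
We use the Salem--Zygmund argument. Let $Y=d_m^{-1/2}\sum\pm e_j$, with independent random signs. Homogeneity and Cauchy's estimates on $(1+1/m)D$ give $\|Y\|_{C^j(\overline D)}\le Cm^j\sup_D|Y|$. By \eqref{Phi} we always have $\sup_D|Y|\le d_m^{1/2}\le Cm^\lambda$. So it is enough to bound $|Y|$ on $m^{-n}$-nets of $\overline D$ and $D_0$, which together have at most $Cm^{2n^2}$ points. By Hoeffding's inequality, $|Y(z)|>\tau\Phi_m(z)^{1/2}$ has probability at most $4e^{-\tau^2/4}$. Take $\tau=C\sqrt{\log m}$ with $C$ large, and use \eqref{Phi}.
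\end{proof}

Following the strategy of Sibony \cite{Si}, also used in \cite{Du}, we cut off a meromorphic function near its poles. Let $\chi$ be smooth, equal to $0$ on $[0,\frac18]$ and to $1$ on $[\frac14,\infty)$. Put $u_m=\chi(|s|^2)Y_m/s$. Then $\dbar u_m=\chi'(|s|^2)Y_m\,d\bar s$, so
\begin{equation}\label{um}
\sup_D|u_m|\le C\sqrt{\log m},\qquad\sup_D|\dbar u_m|\le Cm^{-\lambda/2}\sqrt{\log m}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{unif}]
(a) First let $\Omega=D$, for which $\mathbf a=2\lambda$. Put $c_j=2^{j\lambda/2}j^{-2}$ and $U=\sum_{j\ge1}c_ju_{2^j}$. By homogeneity of the $Y_m$, this series converges with all derivatives on compact subsets of $D$. By \eqref{um}, the series for $f=\dbar U$ converges uniformly on $\overline D$.

For $\frac34\le t<1$ define
\[
L_{m,t}(\varphi)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{S^{n-1}}\varphi(te^{i\theta}x)\,e^{-i(m-2)\theta}\,\overline{Y_m(x)}\,dx\,d\theta .
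\]
This functional annihilates holomorphic functions, because polynomials of degree $m-2$ are orthogonal to $\mathcal H_m$ on the sphere. Also $L_{m,t}(u_{m'})$ equals $t^{m-2}$ if $m'=m$, and is $0$ otherwise. Every solution $u$ differs from $U$ by a holomorphic function. Hence
\[
\sup_{tD}|u|\ge|L_{2^j,t}(u)|=c_jt^{2^j-2}.
\]
Choose $2^j\approx(1-t)^{-1}$.

For general $\Omega$, take the Peirce $2$-projection $\pi$ of a tripotent of rank two. It is a linear retraction of $\Omega$ onto a domain linearly equivalent to IV$(\mathbf a+2)$ \cite{Lo}. For matrix domains, $\pi$ keeps the upper left $2\times2$ block, or the $4\times4$ block in the skew-symmetric case. The form $\pi^*f$ has the required properties, since its solutions restrict to solutions for $f$.

(b) Let $D=\mathrm{IV}(3)$, and let $D^\circ$ be its polar body. Let $\kappa\ge0$ be a smooth convex function on $\mathbb R$ that vanishes exactly on $(-\infty,0]$. Then
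\[
\psi(z)=\int_{D^\circ}\kappa(\Real\xi(z)-1)\,dv_\xi
\]
is smooth, convex and proper, and its zero set is $\overline D$. So $\Omega=\{(z,w)\in\C^3\times\C:\psi(z)+|w|^2<1\}$ is smoothly bounded and convex, and it contains $D\times\{|w|<1\}$.

On $\overline\Omega$, the modulus $|w|$ stays away from $1$ when $z$ lies outside a neighborhood of $\overline D$. We can therefore choose $N_j$ so large that $\sup_\Omega|w^{N_j}\dbar u_{2^j}|\le2\sup_D|\dbar u_{2^j}|$, and that $U=\sum c_jw^{N_j}u_{2^j}$ converges in $C^\infty(\Omega)$. Then $f=\dbar U$ is continuous on $\overline\Omega$. Every solution satisfies $L_{2^j,t}(u(\cdot,w))=c_jt^{2^j-2}w^{N_j}$. Letting $t,w\to1$ gives $\sup_\Omega|u|\ge c_j$ for all $j$, and $c_j\to\infty$.
\end{proof}

\section{Sharpness of the pointwise estimates}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Let $b_a(w)=c_n\,v(I_a)^{-1}(1-4\|w-a\|_a)_+$, where $c_n$ is chosen so that $\int b_a\,dv=1$. By circular symmetry, $\int b_a\overline{K_z}\,dv=\overline{K_z(a)}$. Put
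\[
U(w)=\int_{\Omega\setminus(z+\frac13I_z)}b_a(w)\,e^{i\arg K_z(a)}\,dv_a .
\]
If $b_a(w)\ne0$, then $a\in w+\frac13I_w$ by \eqref{slow}. Hence $U(z)=0$, and $|U|+|dU|_g\le C_n$ almost everywhere. The canonical solution $u=U-PU$ for the form $\dbar U$ satisfies
\[
|u(z)|=\int_{\Omega\setminus(z+\frac13I_z)}|K_z|\,dv\ge(1-3^{-2n})\int_\Omega|K_z|\,dv .
\]
The inequality holds because the circular means of $|K_z|$ about $z$ increase with the radius. Divide $U$ by $C_n$.
\end{proof}

\subsection{A convex domain on which the upper bound fails}

We construct a Hartogs domain over $D\times G$, where $D=\mathrm{IV}(11)$ and $G$ is a planar lens. A corner of $G$ will amplify a single term $s(z)^k$ of the Bergman kernel. A small perturbation of the domain will then couple this term to $u_{2k+2}$.

Keep the notation of Section 5, with $n=11$ and $\lambda=9/2$, and put
\[
\Delta=1-2|z|^2+|s|^2=(1-t_1^2)(1-t_2^2).
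\]
Let $\rho_\pm=2-|\zeta\mp i|^2$ and $G=\{\zeta\in\C:\rho_+>0,\ \rho_->0\}$. This lens has right angles at $\pm1$. The map
\[
\eta=x+i\theta=2\log\frac{1+\zeta}{1-\zeta}
\]
sends $G$ onto the strip $|\theta|<\pi/2$. We have $\cos\theta=\rho_+\rho_-/|1-\zeta^2|^2$ and $1-\zeta^2=\cosh^{-2}(\eta/4)$. On $D\times G$ consider the weights
\[
W_1=(\Delta\rho_+\rho_-)^\ell|1-\zeta^2|^6,\qquad W_0=W_1(1+\epsilon\Delta\cos^2\theta),\qquad W=W_0+W_1E .
\]

\begin{lem}\label{concave}
There are positive integers $\ell$ and $M$ such that $W^{1/(2M)}$ is concave whenever $0\le\epsilon\le1$ and $E$ is real with $\|E\|_{C^2}\le\frac12$.
\end{lem}

\begin{proof}
Consider a real line $(z+tX,\zeta+tZ)$ through a point of $D\times G$. The homogeneous polynomial $\mu^4-2|z|^2\mu^2+|s|^2$ has the real roots $\mu=\pm t_1,\pm t_2$. By G\aa rding's theorem \cite{Ga}, it is hyperbolic with respect to $(1,z)$ for each $z\in D$. So $\Delta$ has only real zeros along our line, and the same is clear for $\rho_\pm$.

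Thus $V_0=-\log(\Delta\rho_+\rho_-)$ equals a constant minus $\sum_{j=1}^8\log(1+\mu_jt)$, with $\mu_j$ real. At $t=0$ this gives $(V_0')^2\le8V_0''$ and $V_0''\ge T^{-2}$, where $(-T,T)$ is the largest symmetric interval on which the line stays in $D\times G$.

We have $T|X|\le1$. Since $G$ lies in a right-angled sector at each vertex, we also have $T|Z|\le\min|1\pm\zeta|\le|1-\zeta^2|$. Hence
\[
q:=|X|^2+|Z|^2|1-\zeta^2|^{-2}\le2V_0'' .
\]
The remainder $V_1=-\log W-\ell V_0$ satisfies $(V_1')^2+|V_1''|\le Cq$ with an absolute constant, because $d\eta/d\zeta=4/(1-\zeta^2)$. So for a large fixed $\ell$, the function $V=-\log W$ satisfies $V''\ge\ell V_0''/2$. Then $(V')^2\le2MV''$ for large $M$, which is the required concavity.
\end{proof}

Fix $\ell$ and $M$. Put $\gamma=1+\ell/2$ and $J=(1-\zeta^2)^{\ell+4}/4$. Then
\begin{equation}\label{J}
W_1\,dv_\zeta=\Delta^\ell|J|^2\cos^\ell\theta\,dv_\eta,\qquad|J|\approx e^{-(\gamma+1)|x|}.
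\end{equation}
Let $K^0_a$ be the reproducing kernel of the weighted Bergman space $A^2(D\times G,W_0)$ at $a$. We compute it by Fourier transform and residues, as Barrett \cite{Ba} did for the worm domain.

\begin{lem}\label{mode}
Fix a sufficiently small $\epsilon>0$. For each integer $k\ge1$ there are a number $\gamma_k\in[\gamma,\gamma+\frac14]$, points $a_R\in D\times G$ and numbers $A_R>0$ with the following properties as $R\to\infty$. The $D$-component of $a_R$ tends to $0$, and
\[
K^0_{a_R}/A_R\longrightarrow F_k:=s(z)^ke^{-\gamma_k\eta}/J .
\]
The convergence holds in $L^1(W_1)$, and uniformly on $D\times G'$ for each compact $G'\subset G$.
\end{lem}

\begin{proof}
For $\m=(m_1,m_2)$ with $m_1\ge m_2\ge0$, let $\mathcal P_\m=s^{m_2}\mathcal H_{m_1-m_2}$. This is a space of polynomials of degree $|\m|=m_1+m_2$. By Faraut and Kor\'anyi \cite{FK}, for $\nu\ge n$ these spaces form an orthogonal decomposition of $A^2(D,\Delta^{\nu-n})$. On $\mathcal P_\m$, the squared norm is $c_\nu/((\nu)_{m_1}(\nu-\lambda)_{m_2})$ times the squared Fock norm. Taking $\nu=n+\ell$, we obtain, for $p\in\mathcal P_\m$,
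\[
\epsilon\int_D|p|^2\Delta^{\ell+1}dv=t_\m\int_D|p|^2\Delta^\ell dv,\qquad t_\m=\frac{c\,\epsilon}{(m_1+\nu)(m_2+\nu-\lambda)} .
\]
Let $K_\m$ be the reproducing kernel of $\mathcal P_\m\subset L^2(D,\Delta^\ell)$. Let $a=(z',\zeta')$, where $\eta(\zeta')=-R$ is real. By \eqref{J},
\begin{equation}\label{series}
K_a^0(z,\zeta)=\frac1{J(\zeta)J(\zeta')}\sum_\m K_\m(z,z')\,\kappa_\m(\eta+R).
\end{equation}
Here $\kappa_\m(\eta-\overline{\eta'})$ is the Bergman kernel of the strip with weight $\cos^\ell\theta+t_\m\cos^{\ell+2}\theta$.

Plancherel's theorem gives
\[
\kappa_\m(\eta)=\frac1{2\pi}\int_{\mathbb R}\frac{e^{i\tau\eta}\,d\tau}{B_\ell(\tau)+t_\m B_{\ell+2}(\tau)},
\]
where, by Cauchy's beta integral,
\[
B_\ell(\tau)=\int_{-\pi/2}^{\pi/2}e^{-2\tau\theta}\cos^\ell\theta\,d\theta=\frac{\pi\,2^{-\ell}\,\ell!}{\Gamma(\gamma+i\tau)\Gamma(\gamma-i\tau)} .
\]
Put $\gamma_\m=\big(\gamma^2+\frac14(\ell+1)(\ell+2)t_\m\big)^{1/2}$, and choose $\epsilon$ so that $\gamma_\m\le\gamma+\frac14$ for all $\m$. Then
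\[
\kappa_\m(\eta)=c\int_{\mathbb R}e^{i\tau\eta}\,\frac{\Gamma(\gamma+1+i\tau)\Gamma(\gamma+1-i\tau)}{\tau^2+\gamma_\m^2}\,d\tau,\qquad c>0 .
\]
The product of Gamma functions decays like $e^{-\pi|\Real\tau|}$ times a power. So $\kappa_\m$ is uniformly bounded on $|\theta|\le\pi/2$, and we may move the contour to $\Imag\tau=\gamma+\frac12$. Uniformly in $\m$ and $\theta$, this gives
\begin{equation}\label{res}
\kappa_\m(\eta)=c_\m e^{-\gamma_\m\eta}+O(e^{-(\gamma+1/2)x}),\qquad|\kappa_\m(\eta)|\le Ce^{-\gamma_\m x},
\end{equation}
with $0<c_\m\le C$. The second bound holds for all real $x$.

We now select one term of \eqref{series}. For real $y\ge0$, let $\varphi(y)$ be given by the formula for $\gamma_\m$ with $m_1=m_2=y$. The function $((y+\nu)(y+\nu-\lambda))^{-1/2}$ is strictly convex and decreasing, and hence so is $\varphi$. Moreover $\gamma_\m\ge\varphi(|\m|/2)$, with equality only if $m_1=m_2$. So if $\alpha=-\varphi'(k)/2>0$, then $\gamma_\m+\alpha|\m|$ attains its minimum only at $\m=(k,k)$.

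Put $\gamma_k=\varphi(k)$ and $z_0=(\frac12,0,\dots,0)$, and take $z'=e^{-\alpha R}z_0$. For $r^2=2/3$, homogeneity gives $K_\m(z,z_0)=(3/4)^{|\m|}K_\m(rz,2rz_0)$. Both $rz$ and $2rz_0$ lie in the compact set $r\overline D$, so $\sum_\m\sup_D|K_\m(\cdot,z_0)|<\infty$. Also $K_{(k,k)}(\cdot,z_0)$ is a positive multiple of $s^k$.

Let $A_R$ be a suitable constant multiple of $e^{-(\gamma_k+2\alpha k)R}/J(\zeta')$. By \eqref{res} and dominated convergence in \eqref{series}, $K^0_{a_R}/A_R\to F_k$ uniformly on $D\times G'$. These quotients are bounded by $C_ke^{(\gamma+1/4)|x|}/|J|$, which lies in $L^1(W_1)$ by \eqref{J}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
All constants below are independent of $k$.

\emph{The domain.} Let $0\le b\le1$ be smooth, supported in $[\frac12,5]$ and equal to $1$ on $[1,4]$. Put
\[
b_k=b\big(k(1-|s|^2)\big),\qquad Z_k=s^{k+1}\overline{Y_{2k+2}},\qquad\sigma_k=k^{-17/8}\,b_k\Real Z_k .
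\]
Replacing $Y_{2k+2}$ by $iY_{2k+2}$ if necessary, we may assume that
\begin{equation}\label{half}
\int_Db_k|s|^{-2}(\Real Z_k)^2\Delta^\ell\,dv\ge\frac12\int_Db_k|s|^{-2}|Z_k|^2\Delta^\ell\,dv .
\end{equation}
By Lemma \ref{random}, $\|\sigma_k\|_{C^2(\overline D)}\le Ck^{-1/8}\sqrt{\log k}$.

Choose $0\le\omega\in C_0^\infty(G)$, not identically zero, supported so near $0$ that $\Real(e^{-\gamma_k\bar\eta}J)\ge\frac18$ on its support for all $k$. Let $\mathcal K=\{2^{2^j}:j\ge j_0\}$ and
\[
E=\omega(\zeta)\sum_{k\in\mathcal K}\sigma_k(z),
\]
with $j_0$ so large that $\|E\|_{C^2}\le\frac12$. By Lemma \ref{concave},
\[
\Omega=\{(z,\zeta,w)\in D\times G\times\C^M:|w|^{2M}<W(z,\zeta)\}
\]
is a bounded convex domain.

Let $K^W_a$ be the reproducing kernel of $A^2(D\times G,W)$. We integrate over the fibers, as in the Forelli--Rudin construction. The Bergman kernel of $\Omega$ at $(a,0)$ is $M!\,\pi^{-M}K_a^W$, and its $L^1(\Omega)$ norm is $\|K^W_a\|_{L^1(W)}$. For a bounded function $U$ of $z$ alone, $PU(a,0)=\langle U,K^W_a\rangle_W$.

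\emph{The kernel.} Fix $k\in\mathcal K$, and take $a_R$ and $A_R$ from Lemma \ref{mode}. The weights $W$ and $W_0$ are comparable, and for $H\in A^2(D\times G,W)$ we have
\[
\langle H,K^W_a-K^0_a\rangle_W=-\int H\,\overline{K^0_a}\,E\,W_1\,dv .
\]
Hence $(K^W_{a_R}-K^0_{a_R})/A_R$ converges in $L^2(W)$ to the holomorphic function $F_k'$ that represents the functional $H\mapsto-\int H\overline{F_k}EW_1\,dv$.

We claim that the terms $\sigma_{k'}$ with $k'\ge k$ contribute nothing to this functional. The function $\sigma_{k'}$ is invariant under $z\mapsto e^{it}z$. So only the part of $H$ that is homogeneous of degree $2k$ in $z$ matters. Under $SO(n)$, the function $\sigma_{k'}$ has the type of $\mathcal H_{2k'+2}$, and this type does not occur in polynomials of degree $2k$. This proves the claim.

If $k'<k$ belongs to $\mathcal K$, then $k'\le\sqrt k$, and so $|s|^k\le e^{-\sqrt k/4}$ on the support of $\sigma_{k'}$. Therefore
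\begin{equation}\label{limit}
K^W_{a_R}/A_R\to F_k+F_k'\ \text{ in }L^1(W),\qquad\|F'_k\|_{L^2(W)}\le Ce^{-\sqrt k/4}.
\end{equation}

\emph{Two integrals.} In polar coordinates on $D$, Lebesgue measure has density $c(t_1^2-t_2^2)^{n-2}t_1t_2$ \cite{FK}. Thus the set $\{1-t_2^2<y\}$ has $\Delta^\ell dv$-measure $cy^L$ for $0<y\le1$, where $L=n+2\ell$. Since $1-t_2^2\le1-|s|^2\le2(1-t_2^2)$, it follows that
\[
\int_D|s|^k\Delta^\ell dv\le Ck^{-L},\qquad\int_Db_k\Delta^\ell dv\ge ck^{-L}.
\]
In particular, $\|F_k\|_{L^1(W)}\le Ck^{-L}$.

Let $U=u_{2k+2}(z)$. It has the $SO(n)$-type of $\mathcal H_{2k+2}$, so only the term $\sigma_k$ contributes to $\langle U,F_k\rangle_W$. On the support of $b_k$ we have $U\bar s^k=\overline{Z_k}/|s|^2$. Hence
\[
\langle U,F_k\rangle_W=k^{-17/8}\int_Db_k|s|^{-2}\,\overline{Z_k}\,(\Real Z_k)\,\Delta^\ell dv\cdot\int\omega\,e^{-\gamma_k\bar\eta}J\cos^\ell\theta\,dv_\eta .
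\]
The last integral has modulus at least $c$. By Schur orthogonality, the $SO(n)$-average of $|Y_m|^2$ is $\Phi_m$. So by \eqref{half} and \eqref{Phi}, the real part of the first integral is at least
\[
\frac12\int_Db_k|s|^{2k}\Phi_{2k+2}\,\Delta^\ell dv\ge\frac12\int_Db_k|s|^{6k+4}\Delta^\ell dv\ge ck^{-L}.
\]
Thus $|\langle U,F_k\rangle_W|\ge ck^{-17/8-L}$.

\emph{Conclusion.} Let $u=U-PU$ be the canonical solution for $f_k=\dbar U$ on $\Omega$. Since $U$ vanishes near $z=0$, we have $u(a_R,0)=-\langle U,K^W_{a_R}\rangle_W$ for large $R$. By \eqref{limit} and \eqref{um}, for large $k\in\mathcal K$,
\[
\lim_{R\to\infty}\frac{|u(a_R,0)|}{\|K_{(a_R,0)}\|_{L^1(\Omega)}}=\frac{|\langle U,F_k+F_k'\rangle_W|}{\|F_k+F'_k\|_{L^1(W)}}\ge ck^{-17/8}.
\]
On the other hand, \eqref{um} gives $\sup_\Omega|f_k|\le Ck^{-9/4}\sqrt{\log k}$, and $9/4>17/8$.

Consider the Banach space of $\dbar$-closed forms that are continuous on $\overline\Omega$. For each $p\in\Omega$, the functional $f\mapsto u(p)/\|K_p\|_{L^1}$ is bounded on this space, by H\"ormander's $L^2$ estimate and interior regularity. We have just shown that the norms of these functionals are unbounded. The uniform boundedness principle gives the required form $f$. It satisfies $\|f\|_{g,\infty}<\infty$ by \eqref{comp}.
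\end{proof}

\end{document}
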